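\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}[1]{\Vert #1 \Vert}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Translation Invariant Subspaces For Essentially Unitary Weighted Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A15, 47B37, 42A55, 30H10}
\keywords{Bilateral weighted shift, translation invariant subspace, hyperinvariant subspace, lacunary products}

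\begin{document}

\begin{abstract}
We study the shift $M_z$ on the weighted space $\ell^2(\Z,\omega)$. An old question asks whether $M_z$ and $M_z^{-1}$ always have a common non-trivial closed invariant subspace. We prove that they do whenever $\omega(n+1)/\omega(n)\to1$ as $|n|\to\infty$, with no assumption of monotonicity, convexity or symmetry. Consequently, every invertible bilateral weighted shift whose weights converge at both ends has a non-trivial hyperinvariant subspace. We also treat all weights that are bounded above and below on arbitrarily long intervals, and all weights that tend to infinity at both ends. The generators are built from blocks placed at lacunary frequencies, which in the main case have almost maximal growth.
\end{abstract}

\maketitle

\section{Introduction \& main results}

A sequence $\omega:\Z\to(0,\infty)$ will be called a \textit{weight} if
\begin{equation}\label{eq:weight}
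0<\inf_n\frac{\omega(n+1)}{\omega(n)}\le\sup_n\frac{\omega(n+1)}{\omega(n)}<\infty .
\end{equation}
The space $X=\ell^2(\Z,\omega)$ consists of the formal series $x=\sum_{n\in\Z}\wh x(n)z^n$ for which
\[
\no{x}_X^2=\sum_{n\in\Z}|\wh x(n)|^2\omega(n)^2
\]
is finite. By \eqref{eq:weight}, the shift $M_z$ is bounded and invertible on $X$. Every invertible bilateral weighted shift is unitarily equivalent to such an operator. A closed subspace of $X$ is \textit{translation invariant} if it is invariant under $M_z$ and $M_z^{-1}$. These are exactly the hyperinvariant subspaces of $M_z$, see \cite{Shields}. Whether there is always one other than $\{0\}$ and $X$ is a question going back to the 1974 survey of A. Shields \cite{Shields}. Our goal is to answer it when $M_z$ is essentially unitary, that is, when
\begin{equation}\label{eq:flat}
\lim_{|n|\to\infty}\frac{\omega(n+1)}{\omega(n)}=1 .
\end{equation}

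The question has been answered for several classes of weights. The classical theorem of J. Wermer \cite{Wermer} applies when the norms $\no{M_z^n}$ grow in a non-quasianalytic way. Y. Domar \cite{Domar} used entire functions to treat weights for which $\log\omega$ is odd and has summable second differences. J. Esterle \cite{Esterle} used singular inner functions for monotone weights that are constant on a half-line. A. Atzmon \cite{Atzmon} settled the case of even weights by a positivity argument. J. Esterle and A. Volberg \cite{EV} reached quasianalytic weights through asymptotically holomorphic functions, assuming regularity of $\omega$ and a quantitative relation between its two halves. Their work is linked with the zero-free functions of extremal growth constructed by A. Borichev, H. Hedenmalm and A. Volberg \cite{BHV}. As far as we know, the problem has remained open under \eqref{eq:flat}, even for monotone weights. The recent work on the general hyperinvariant subspace problem discussed in \cite{MT} concerns an operator assembled from non-invertible shifts, and does not bear on it.

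Our starting point is the method by which N. Biehler \cite{Biehler}, following A. Borichev \cite{Borichev}, constructs invariant subspaces of large index in the Bloch spaces. There, the generators are made of lacunary blocks. Their frequencies are chosen inductively, so far apart that each block is seen only at its own scale, and each block has almost maximal growth on a large part of a circle. We use the same two ingredients to produce a vector and an annihilating functional simultaneously. In \cite{Biehler} the size of the blocks comes from the Salem--Zygmund theorem. Our weights are too irregular for a fixed family of blocks, so we adapt the blocks to the weight, with the help of a theorem of J. Bourgain. Reducing a product by successive far-away corrections is also in the spirit of S. Brown's technique \cite{Brown}.

Put $\omega^*(n)=1/\omega(-n)$ and $Y=\ell^2(\Z,\omega^*)$. This is the dual of $X$ under the pairing $\sum_n\wh x(n)\wh y(-n)$. We call $(x,y)\in X\times Y$ a \textit{null pair} if $x\ne0$, $y\neq0$ and
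\[
\sum_{n\in\Z}\wh x(n)\wh y(k-n)=0,\qquad k\in\Z .
\]
In that case the translates of $x$ span a non-trivial translation invariant subspace, since $y$ annihilates them. The existence of a null pair is unaffected if $\omega(n)$ is replaced by $\omega^*(n)$, by $\omega(-n)$, or by $r^n\omega(n)$ with $r>0$.

We identify functions on the unit circle $\T$ with their Fourier series. The measure $m$ is normalized Lebesgue measure, $\no{\cdot}_p$ is the norm of $L^p=L^p(m)$, and \textit{polynomial} means trigonometric polynomial. Null pairs will be obtained from the following lemma.

\begin{lemma}\label{lem:key}
Each of the following conditions implies that a null pair exists.
\begin{enumerate}[(i)]
\item There are polynomials $x_j,y_j$, converging in $X$ and $Y$ respectively to non-zero limits, such that $\liminf_j\no{x_jy_j}_1=0$.
\item There are $c\in(0,1)$ and $C>0$ with this property: for all polynomials $x,y$ without zeros on $\T$ and all $\delta>0$, there are $\tilde x\in X\cap L^2$ and $\tilde y\in Y\cap L^2$ such that
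\[
\no{\tilde x\tilde y}_1\le(1-c)\no{xy}_1,\qquad \no{\tilde x-x}_X^2+\no{\tilde y-y}_Y^2\le C\no{xy}_1,
\]
and the constant terms of $\tilde x-x$ and $\tilde y-y$ have modulus less than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), the $k$-th Fourier coefficient of $x_jy_j$ converges to $\sum_n\wh x(n)\wh y(k-n)$, where $x,y$ are the limits. Hence this sum is zero.

In case (ii), we may replace $\tilde x,\tilde y$ by long partial sums and add small constants. So, after changing $c$ and $C$, they can be taken to be polynomials without zeros on $\T$. Start from $x_0=y_0=1$ and iterate, with $\delta=2^{-j-2}$ at the step starting from $x_j,y_j$. Then $\no{x_jy_j}_1\le(1-c)^j$, the increments decrease geometrically in norm, and the constant terms stay within $1/2$ of $1$. Thus (i) holds.
\end{proof}

Our first two results do not require \eqref{eq:flat}.

\begin{theorem}\label{thm:thick}
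Suppose that $\log\omega$ is bounded on a set containing arbitrarily long intervals of integers. Then $\ell^2(\Z,\omega)$ has a non-trivial translation invariant subspace.
\end{theorem}

In particular, a weight that is constant on one half-line may be arbitrary on the other.

\begin{theorem}\label{thm:up}
Suppose that $\omega(n)\to\infty$ as $|n|\to\infty$, or that $\omega(n)\to0$ as $|n|\to\infty$. Then $\ell^2(\Z,\omega)$ has a non-trivial translation invariant subspace.
\end{theorem}

Under \eqref{eq:flat}, these theorems leave only the weights that tend to $0$ at one end and to $\infty$ at the other. This is the hardest case, and it is where blocks of almost maximal growth are needed. Together, the three cases give our main result.

\begin{theorem}\label{thm:main}
If $\omega(n+1)/\omega(n)\to1$ as $|n|\to\infty$, then $\ell^2(\Z,\omega)$ has a non-trivial translation invariant subspace.
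\end{theorem}

\begin{corollary}\label{cor:shift}
Let $Te_n=w_ne_{n+1}$ be an invertible bilateral weighted shift on $\ell^2(\Z)$. If $|w_n|$ has a limit as $n\to+\infty$ and a limit as $n\to-\infty$, then $T$ has a non-trivial hyperinvariant subspace.
\end{corollary}

The corollary covers every weight whose logarithm has summable second differences. In particular, it covers every weight whose logarithm is convex or concave on each half-line, whatever the relation between the two halves.

\begin{remark}
We do not settle the question for arbitrary weights. Theorems \ref{thm:thick} and \ref{thm:up} use only \eqref{eq:weight}, but Sections 4 and 5 use \eqref{eq:flat} in an essential way.
\end{remark}

Sections 2 and 3 contain the proofs of Theorems \ref{thm:thick} and \ref{thm:up}. The blocks of almost maximal growth are built in Section 4. In Section 5 they are used to prove Theorem \ref{thm:main} and Corollary \ref{cor:shift}.

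\section{Weights bounded on long intervals}

Let $\omega$ be as in Theorem \ref{thm:thick}. We first choose the frequencies. We claim that there are $b>1$ and integers $k_\nu$, with $|k_\nu|\to\infty$, such that for each $j\in\Z$ we have $b^{-1}\le\omega(k_\nu+j)\le b$ for large $\nu$, and such that one of the following holds for all $j$:
\begin{enumerate}[(a)]
\item $\omega(-k_\nu+j)\to0$;
\item $b^{-1}\le\omega(-k_\nu+j)\le b$ for large $\nu$;
\item $\omega(-k_\nu+j)\to\infty$.
\end{enumerate}
Indeed, take $k_\nu$ in the given intervals, with its distance to the endpoints and to $0$ tending to infinity. Along a subsequence, $\log\omega(-k_\nu+j)$ has a limit in $[-\infty,\infty]$ for each $j$. If these limits form a bounded set, we have (b). Otherwise a diagonal argument gives a further subsequence and integers $j_\nu$, small compared with the distances just mentioned, such that $\log\omega(-k_\nu+j_\nu)$ tends to $-\infty$ or to $+\infty$. Replacing $k_\nu$ by $k_\nu-j_\nu$ and using \eqref{eq:weight}, we get (a) or (c).

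Let $\Phi(\ell)=11+(1+\ell^2)^{1/4}$. For polynomials $x,y$ without zeros on $\T$, write $\ell=\log|y/x|$ and
\[
J(x,y)=\int_\T|xy|\,\Phi(\ell)\,dm,\qquad D(x,y)=\int_\T|xy|\,\Phi(\ell)^{-3}\,dm .
\]

\begin{lemma}\label{lem:riesz}
There are $c,C>0$ with the following property. Given such $x,y$ and $0<a\le1/4$, there are polynomials $\tilde x,\tilde y$ without zeros on $\T$ such that
\begin{enumerate}[(i)]
\item $J(\tilde x,\tilde y)\le(1+Ca^3)J(x,y)-ca^2D(x,y)$;
\item $\no{\tilde x-x}_X^2+\no{\tilde y-y}_Y^2\le Ca^2D(x,y)$;
\item the spectra of $\tilde x-x$ and $\tilde y-y$ avoid any prescribed finite set.
\end{enumerate}
\end{lemma}

We postpone the proof until the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Start from $x_1=y_1=1$ and apply Lemma \ref{lem:riesz} repeatedly, with $a_j=1/(4\sqrt j)$. By (iii) we may arrange that the increments have disjoint spectra, which do not contain $0$. Write $J_j=J(x_j,y_j)$ and $D_j=D(x_j,y_j)$.

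Since $\sum a_j^3<\infty$, (i) shows that $J_j$ is bounded and that $\sum a_j^2D_j<\infty$. By (ii) and orthogonality, $x_j$ converges in $X$ and $y_j$ converges in $Y$. Both limits have constant term $1$. Since $\sum a_j^2=\infty$, we have $\liminf D_j=0$. H\"older's inequality gives $\no{x_jy_j}_1\le J_j^{3/4}D_j^{1/4}$, so Lemma \ref{lem:key}(i) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:riesz}]
Put $p=e^\ell/(1+e^\ell)$. Let $q=1$, $q=p$ or $q=0$ in the cases (a), (b), (c) respectively. For $w\in\T$, define
\[
u=-a(pw+q\bar w),\qquad v=a\big((1-p)\bar w+(1-q)w\big).
\]
Then $|u|,|v|\le1/2$. With $\sigma=w+\bar w$ and $\rho=-(p+q)\sigma/2$, we have $\bar v=u+a\sigma$ and $\re u=a\rho$. Therefore
\begin{align*}
|1+u||1+v|&=1+a(2\rho+\sigma)+|u|^2+a^2\sigma\rho+O(a^3),\\
\log\frac{|1+v|}{|1+u|}&=a\sigma-a^2\big(\sigma\rho+\sigma^2/2\big)+O(a^3).
\end{align*}
The means over $w$ of $\sigma^2$, $\sigma\rho$ and $|u|^2$ are $2$, $-(p+q)$ and $a^2(p^2+q^2)$. The first three derivatives of $\Phi$ are bounded, so Taylor's formula gives
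\begin{equation}\label{eq:taylor}
\int_\T|1+u||1+v|\,\Phi\Big(\ell+\log\frac{|1+v|}{|1+u|}\Big)dm(w)=\Phi(\ell)+a^2Q(\ell)+O\big(a^3\Phi(\ell)\big),
\end{equation}
where
\[
Q=\Phi''+(1-p-q)\Phi'-\big(p(1-p)+q(1-q)\big)\Phi .
\]
Now $\Phi'$ has the sign of $\ell$ and $|\Phi'|\le1/2$. Considering $\ell\ge0$ and $\ell\le0$ separately, we find that $(1-p-q)\Phi'\le p(1-p)$. Hence
\[
Q\le\frac{2-\ell^2}{4(1+\ell^2)^{7/4}}-10\,p(1-p)\le-c\,\Phi^{-3}.
\]
The last inequality holds because $p(1-p)\ge1/10$ for $|\ell|\le2$, while for $|\ell|\geq2$ the first term is negative and of order $|\ell|^{-3/2}$.

Next replace the continuous function $p$ on $\T$ by a Fej\'er mean that is uniformly very close to it, and change $q$ accordingly. Substitute $w=z^{k_\nu}$ and set $\tilde x=x(1+u)$, $\tilde y=y(1+v)$. For continuous $\Theta$, the integral of $\Theta(\zeta,\zeta^{k_\nu})$ over $\T$ tends to the integral of $\Theta$ over $\T^2$. So \eqref{eq:taylor} gives (i) for large $\nu$, and (iii) is clear.

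For (ii), note that $|x|^2p^2=|y|^2(1-p)^2=|xy|\,p(1-p)$ for the original $p$. The terms $axp\,z^{k_\nu}$ and $ay(1-p)z^{-k_\nu}$ therefore have squared norms, in $X$ and $Y$ respectively, at most
\[
2b^2a^2\int_\T|xy|\,p(1-p)\,dm\le Ca^2D(x,y).
\]
The other two terms are $axq\,z^{-k_\nu}$ and $ay(1-q)z^{k_\nu}$. In case (b) they satisfy the same bound. In cases (a) and (c), one of them vanishes and the norm of the other tends to $0$.
\end{proof}

\section{Weights tending to infinity at both ends}

Here $y$ is replaced by a random sum of narrow peaks, and $x$ is made small at each peak. We use two standard facts about a Poisson point process $\{\zeta_i\}$ on $\T$ with finite intensity measure $\lambda$, see \cite{LP}. First, for $f$ with values in a Hilbert space, $\sum_if(\zeta_i)$ has mean $\int f\,d\lambda$ and variance $\int\no{f}^2d\lambda$. Second, there is the Mecke formula: for $\Theta\geq0$,
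\[
\E\sum_i\Theta\big(\zeta_i,\{\zeta_j\}_{j\ne i}\big)=\int_\T\E\,\Theta\big(\zeta,\{\zeta_j\}\big)\,d\lambda(\zeta).
\]

\begin{proof}[Proof of Theorem \ref{thm:up}]
Passing to $\omega^*$ if necessary, assume that $\omega(n)\to\infty$. Let $\Sigma(M)=\sum_{|n|\le M}\omega(n)^{-2}$. If $\Sigma$ is bounded, then $(1-z,\sum_{n\in\Z}z^n)$ is a null pair. So assume that $\Sigma(M)\to\infty$. We verify Lemma \ref{lem:key}(ii).

Fix an integer $q\geq2$ so large that, for every $M\geq1$, the Fej\'er kernel $K$ of degree $qM$ satisfies
\begin{equation}\label{eq:fejer}
\int_{-\pi}^{\pi}\min(2,M|\theta|)\,K(e^{i\theta})\,\frac{d\theta}{2\pi}\le\frac1{16}.
\end{equation}
This is possible because the integral is $O(q^{-1}\log q)$. Since $\Sigma(M)=O(M)$, there are arbitrarily large $M$ with $\Sigma(qM)\le2q\Sigma(M)$. We use only such $M$.

Let $x,y$ be polynomials without zeros on $\T$, and put $\eps=\no{xy}_1$ and $t=|y/x|$. Take $n_1$ large, let $\eta=\sup_{|n|>n_1}\omega(n)^{-2}$, and then take $M$ much larger. Define
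\[
S=\sum_{n_1<|n|\le M}\omega(n)^{-2},\qquad k(z)=\frac1S\sum_{n_1<|n|\le M}\omega(n)^{-2}z^n .
\]
For large $M$ we have $S\ge\Sigma(M)/2$. Hence
\[
\no{k}_X^2=\frac1S,\qquad\no{k}_2^2\le\frac\eta S,\qquad\no{K}_Y^2\le4qS,\qquad|1-k(e^{i\theta})|\le\min(2,M|\theta|).
\]
Let $\{\zeta_i\}$ have intensity $St\,dm$, and set
\[
\tilde y(z)=\sum_i\frac{y(\zeta_i)}{St(\zeta_i)}K(z\bar\zeta_i),\qquad x'(z)=\sum_ix(\zeta_i)k(z\bar\zeta_i),\qquad\tilde x=x-x'.
\]

The mean of $\tilde y$ is a Fej\'er mean of $y$, and so tends to $y$ in $Y$ as $M\to\infty$. The variance of $\tilde y$ in $Y$ is $\eps\no{K}_Y^2/S\le4q\eps$. Its constant term has mean $\wh y(0)$ and variance $\eps/S$.

The constant term of $x'$ is zero. The mean of $x'$ is $\sum_{n_1<|n|\le M}\wh{tx}(n)\omega(n)^{-2}z^n$, and $|tx|=|y|$. Therefore
\[
\E\no{x'}_X^2\le\eta\no{y}_2^2+\eps,\qquad\E\no{x'}_2^2\le\eta^2\no{y}_2^2+\eta\eps .
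\]
By the Mecke formula and \eqref{eq:fejer},
\begin{align*}
\E\no{\tilde x\tilde y}_1&\le\int_\T\!\int_\T|y(\zeta)|K(z\bar\zeta)\,\E\big|x(z)-x(\zeta)k(z\bar\zeta)-x'(z)\big|\,dm(z)\,dm(\zeta)\\
&\le\int_\T\!\int_\T|y(\zeta)|K(z\bar\zeta)|x(z)-x(\zeta)|\,dm(z)\,dm(\zeta)+\frac\eps{16}+\no{y}_\infty\E\no{x'}_1 .
\end{align*}
The double integral in the last line tends to $0$ as $M\to\infty$. Choosing $n_1$ and then $M$ large, we obtain
\[
\E\no{\tilde x\tilde y}_1\le\eps/8,\qquad\E\big(\no{\tilde x-x}_X^2+\no{\tilde y-y}_Y^2\big)\le(4q+2)\eps,
\]
with $\eps/S$ as small as we wish. By Markov's inequality, some realization satisfies Lemma \ref{lem:key}(ii) with $c=1/2$ and $C=4(4q+2)$.
\end{proof}

\section{Blocks of almost maximal growth}

In this section and the next we assume \eqref{eq:flat} together with
\begin{equation}\label{eq:chiral}
\lim_{n\to+\infty}\omega(n)=0,\qquad\lim_{n\to-\infty}\omega(n)=\infty .
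\end{equation}
A block is a function of a variable $w\in\T$, for which we later substitute $z^N$. Accordingly we use the seminorms
\[
\no{f}_{X,N}^2=\sum_{n\ne0}|\wh f(n)|^2\omega(nN)^2,\qquad\no{f}_{Y,N}^2=\sum_{n\ne0}|\wh f(n)|^2\omega^*(nN)^2 .
\]
The aim of the section is the following statement.

\begin{proposition}\label{prop:block}
There is $C_0\ge1$ such that, for infinitely many $N\geq1$, there are $A,B\in L^2$ with
\[
\wh A(0)=\wh B(0)=1,\qquad\no{A}_{X,N}\le C_0,\qquad\no{B}_{Y,N}\le C_0,\qquad\no{AB}_1\le1-\frac1{C_0}.
\]
\end{proposition}

\subsection{Preliminary results}

For $k\ge1$ put
\[
\chi(k)=\min\big(\log\omega(-k),\,\log\omega^*(-k)\big).
\]
Then $\chi(k)\to\infty$ and $\chi(k+1)-\chi(k)\to0$. For $f$ in the Hardy space $H^2$, set
\[
\no{f}_N^2=\sum_{n\ge1}|\wh f(n)|^2e^{-2\chi(nN)} .
\]
This seminorm dominates both $\no{f}_{X,N}$ and $\no{f}_{Y,N}$. We write $P_{\le n}$ and $P_{>n}$ for the Fourier projections onto the indicated frequencies.

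Let $h$ be analytic in the unit disc $\D$, with $h(0)=0$ and $\re h$ bounded. Put $B=e^h$ and $F=e^{-h}$. Let $E$ be a finite set of positive integers such that
\begin{equation}\label{eq:E}
e^{\chi(nN)}=\omega(-nN)\quad(n\in E),\qquad\mu:=\sum_{n\in E}|\wh B(n)|^2e^{-2\chi(nN)}>0 .
\end{equation}
Define
\[
\xi_n=\frac{\overline{\wh B(n)}\,e^{-2\chi(nN)}}{\mu},\qquad\xi=\sum_{n\in E}\xi_nw^{-n},\qquad g=P_{\le0}(B\xi),\qquad\RR=P_{>0}(Fg).
\]

\begin{lemma}\label{lem:analytic}
The function $A=F(1-g/\no{g}_2^2)$ satisfies
\[
\wh A(0)=1,\qquad\no{AB}_1^2\le1-\no{g}_2^{-2},\qquad\no{A}_{X,N}\le\no{F}_N+\mu^{-1/2}+\no{\RR}_N .
\]
Moreover, for $l\ge1$,
\begin{equation}\label{eq:R}
\wh\RR(l)=-\sum_{j=1}^l\wh F(l-j)\sum_{n\in E}\sum_{p=0}^n\frac{p+j}{n+l}\,\xi_n\wh B(n-p)\wh h(p+j).
\end{equation}
\end{lemma}

\begin{proof}
We have $\wh g(0)=1$. Hence $\no{g}_2\ge1$ and $\no{AB}_2^2=1-\no{g}_2^{-2}$. Also $Fg=\xi-FP_{>0}(B\xi)$, and the last term contains only positive frequencies. So $Fg=\xi+\RR$. Since $\no{\xi}_{X,N}=\mu^{-1/2}$ by \eqref{eq:E}, the first three assertions follow.

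Let $B_n=P_{\le n}B$ and $\partial=w\,d/dw$. Then $Fg=\sum_{n\in E}\xi_nw^{-n}FB_n$. From $\partial B=B\,\partial h$ we get $\partial B_n=P_{\le n}(B_n\partial h)$, and therefore
\[
\partial(FB_n)=F(\partial B_n-B_n\partial h)=-F\,P_{>n}(B_n\partial h).
\]
For $j\geq1$, the coefficient of $w^{n+j}$ in $B_n\partial h$ is $\sum_{p=0}^n(p+j)\wh h(p+j)\wh B(n-p)$. Comparing the coefficients of $w^{n+l}$ and summing over $n\in E$ gives \eqref{eq:R}.
\end{proof}

Exchanging $\omega$ and $\omega^*$ preserves \eqref{eq:flat}, \eqref{eq:chiral} and $\chi$. In Proposition \ref{prop:block} it only exchanges the roles of $A$ and $B$. Every $n\ge1$ satisfies the first condition in \eqref{eq:E} for $\omega$ or for $\omega^*$. So, given a set $E_0$ of positive integers on which $\wh B$ does not vanish identically, we may assume that there is $E\subset E_0$ as in \eqref{eq:E} with
\begin{equation}\label{eq:third}
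\mu\ge\frac13\sum_{n\in E_0}|\wh B(n)|^2e^{-2\chi(nN)} .
\end{equation}
To prove Proposition \ref{prop:block}, it now suffices to bound $\no{B}_N$, $\no{F}_N$, $\no{\RR}_N$, $\no{g}_2$ and $1/\mu$ by a constant, for infinitely many $N$. We do this separately for two ranges of growth of $\chi$.

\subsection{Weights of rapid growth}

\begin{proof}[Proof of Proposition \ref{prop:block} when $\liminf\chi(k)k^{-1/4}>0$]
Let $a=a(N)>0$ be determined by
\begin{equation}\label{eq:a}
\no{e^{aw}}_N^2=\sum_{n\ge1}\Big(\frac{a^n}{n!}\Big)^2e^{-2\chi(nN)}=1 .
\end{equation}
Then $a(N)\to\infty$. Call $N$ \textit{good} if the terms with $n\le0.9a$ contribute at least $1/2$ to this sum.

Suppose that $N$ is good. Take $h=aw$, and choose $E\subset[1,0.9a]$ with $\mu\ge1/6$. We have $\no{B}_N=\no{F}_N=1$. The numbers $\xi_n\wh B(n)$ are non-negative and sum to $1$, and $\wh B(n-p)\le0.9^p\wh B(n)$ for $n\in E$. Hence $|\wh g(-p)|\le0.9^p$ and $\no{g}_2^2\le6$. In \eqref{eq:R} only the terms with $j=1$, $p=0$ survive, so
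\[
|\wh\RR(l)|\le\frac{a^{l-1}}{(l-1)!}\cdot\frac al=\frac{a^l}{l!}.
\]
Thus $\no{\RR}_N\le1$, and all the required bounds hold.

It remains to show that infinitely many $N$ are good. Suppose that no large $N$ is good. Since $\sum(2n)^{-2}<1/2$, for each large $N$ there is $n>0.9a$ with $a^n/n!\ge e^{\chi(nN)}/(2n)$. Thus
\begin{equation}\label{eq:bad}
0\le\chi(nN)\le n\log\frac{ea}n+\log2n,
\end{equation}
which forces $n\le3a$. Put $n'=\lceil n/1.1\rceil$ and $N'=\lfloor nN/n'\rfloor$. As $N\to\infty$ we have $N'/N\to1.1$. Also $|n'N'-nN|\le n$, so $\chi(n'N')=\chi(nN)+o(n)$.

The $n'$-th term of the sum \eqref{eq:a} for $N'$ is at most $1$. By Stirling's formula and \eqref{eq:bad},
\begin{align*}
\log a(N')&\le\frac{\log n'!+\chi(n'N')}{n'}\le\log\frac{n}{1.1e}+1.1\log\frac{ea}n+o(1)\\
&=\log a+0.1-\log1.1+0.1\log\frac an+o(1)\le\log a+0.016
\end{align*}
for large $N$. Since $0.016<\frac15\log1.1$, iterating the map $N\mapsto N'$ gives a sequence of $N$ along which $a(N)=O(N^{1/5})$. Along it, \eqref{eq:bad} yields $\chi(nN)\le a+\log6a=O((nN)^{1/5})$. This contradicts the assumption on $\chi$.
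\end{proof}

\subsection{Weights of slow growth}

When $\chi$ grows slowly, $e^{aw}$ may reach its maximal size only on a short arc, and then $\no{g}_2$ is large. We need a block that is maximally large on a substantial part of the circle. To express this, let $A(\D)$ be the disc algebra, and for $B\in H^\infty$ put
\begin{align*}
\NN(B)&=\sup\{\no{Bf}_N:\ f\in H^2,\ \no{f}_2\le1\},\\
\NN_\infty(B)&=\sup\{\no{Bf}_N:\ f\in A(\D),\ \no{f}_\infty\le1\}.
\end{align*}
We look for $B$ such that both quantities are comparable to $1$.

We use the following theorem of Bourgain \cite{Bourgain}, combined with Pietsch factorization. \textit{There is an absolute constant $K$ such that, for every bounded operator $T$ from $A(\D)$ to a Hilbert space, there is a probability measure $\nu$ on $\T$ with $\no{Tf}\le K\no{T}\no{f}_{L^2(\nu)}$ for all $f\in A(\D)$.}

Fix $R=10^5$ and $r=1-1/R$. The next lemma says that a block which is large only on a small set can be made to grow further. The cut-off by an outer function in its proof is a standard device, used for example in \cite{Bourgain}.

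\begin{lemma}\label{lem:grow}
There is an absolute constant $\eps_0>0$ with the following property. If $\NN(B)\le1$ and $\NN_\infty(B)\le\eps_0$, then there is an outer function $\phi$ with
\[
\phi(0)=1,\qquad-3\le\log|\phi|\le2R,\qquad\log|\phi(r)|\ge R/2,\qquad\NN(B\phi)\le1 .
\]
\end{lemma}

\begin{proof}
Bourgain's theorem gives $\no{Bf}_N\le K\eps_0\no{f}_{L^2(\nu)}$ for $f\in A(\D)$. We first remove the singular part of $\nu$. If $\psi\in A(\D)$ peaks on a compact set of length zero, we apply the inequality to $(1-\psi^n)f$ and let $n\to\infty$, using $\NN(B)\le1$ on the left. This removes the restriction of $\nu$ to that set. Exhausting the singular part, and then using bounded convergence almost everywhere, we get
\[
\no{Bf}_N^2\le K^2\eps_0^2\int_\T|f|^2\Delta\,dm,\qquad f\in H^\infty,
\]
where $\Delta\ge0$ and $\no{\Delta}_1\le1$.

Let $\theta$ be the outer function with $\theta(0)>0$ and $|\theta|^2=\min(1,1/(\eps_0\Delta))$. Then $\no{B\theta f}_N\le K\sqrt{\eps_0}\no{f}_2$ for $f\in H^\infty$, and
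\[
\no{1-\theta}_2^2\le2(1-\theta(0))\le\int_\T\log^+(\eps_0\Delta)\,dm\le\eps_0 .
\]
Let $P$ be the Poisson kernel of the point $r$, and set
\[
v=\min\Big(P-1,\ \log\frac1{4|1-\theta|}\Big).
\]
We have $-\log8\le v\le2R-2$. Also $v=P-1$ outside a set of measure at most $16e^{4R}\eps_0$. Now $\int(P-1)\,dm=0$ and $\int(P-1)P\,dm=2r^2/(1-r^2)>0.8R$. So, if $\eps_0$ is small enough,
\[
-\tfrac12\le\int_\T v\,dm\le0,\qquad\int_\T vP\,dm\ge R/2 .
\]
Let $\phi$ be the outer function with $\phi(0)=1$ and $\log|\phi|=v-\int v\,dm$. The first three assertions are clear, and $|\phi||1-\theta|\le1/2$. For $f\in H^\infty$,
\[
\no{B\phi f}_N\le\no{B\theta\phi f}_N+\no{B(1-\theta)\phi f}_N\le\big(K\sqrt{\eps_0}\,e^{2R}+\tfrac12\big)\no{f}_2 .
\]
This gives $\NN(B\phi)\le1$ for small $\eps_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block} when $\liminf\chi(k)k^{-1/4}=0$]
We begin with the choice of $N$. Let $\chi\ge1$ on $[k_0,\infty)$. There are arbitrarily large $k'$ at which $\chi(k)k^{-1/4}$ attains its minimum over $[k_0,k']$. Let $k_1$ minimize $\chi$ on $[k',\infty)$, and put $L=\chi(k_1)$. As $k'\to\infty$ we have $L\to\infty$ and $L=O(k_1^{1/4})$. Moreover,
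\[
\chi(k)\ge L\min\big(1,(k/k_1)^{1/4}\big),\qquad k\ge k_0 .
\]
Set
\[
\tau=\lceil8L/R\rceil,\qquad n_0=24R^2\tau,\qquad N=\lceil k_1/n_0\rceil .
\]
Then $N\to\infty$ and $k_1\le n_0N\le k_1+n_0$. Since $n_0=O(L)$ and the increments of $\chi$ tend to $0$, for large $k'$ we have
\begin{equation}\label{eq:chi}
R\tau\le9L,\qquad\chi(n_0N)\le2L,\qquad\chi(nN)\ge L\min\big(1,(n/n_0)^{1/4}\big)\quad(n\ge1).
\end{equation}

Start from $B=1$, which has $\NN(B)\le1$. As long as $\NN_\infty(B)\le\eps_0$, multiply $B$ by the function $\phi$ of Lemma \ref{lem:grow}. We claim that this cannot be done $\tau$ times. Otherwise we obtain an outer function $B$ with
\[
B(0)=1,\qquad\log|B|\ge-3\tau,\qquad|B(r)|\ge e^{4L},\qquad\NN(B)\le1 .
\]
Looking only at the coefficient of $w^{n_0}$ in $Bf$, we see from $\NN(B)\le1$ that $\no{P_{\le n_0}B}_2\le e^{2L}$. Harnack's inequality gives $|B|\le e^{12R\tau}$ on the circle of radius $1-1/(2R)$. By Cauchy's estimates on that circle,
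\[
|B(r)|\le\sqrt{n_0+1}\,e^{2L}+e^{12R\tau}\sum_{n>n_0}\Big(1-\frac1{2R}\Big)^n\le\sqrt{n_0+1}\,e^{2L}+2R .
\]
For large $L$ this is less than $e^{4L}$, which proves the claim.

So after fewer than $\tau$ steps we reach a function $B_1$ with $\NN(B_1)\le1$ and $\no{B_1f}_N>\eps_0$ for some $f$ in the unit ball of $A(\D)$. Write $f=f(0)+4f_1$, so that $f_1(0)=0$ and $\no{f_1}_\infty\le1/2$. Then
\[
\eps_0<\no{B_1}_N+4\no{B_1f_1}_N\le5\max_\pm\no{B_1(1\pm f_1)}_N .
\]
Let $B=e^h=B_1(1\pm f_1)$, with the better sign and $h(0)=0$. We have
\[
\eps_0/5\le\no{B}_N\le\NN(B)\le3/2,\qquad-3\tau\le\re h\le2R\tau,\qquad\no{h}_2\le3R\tau .
\]
By \eqref{eq:third} we may choose $E$ with $\mu\ge\eps_0^2/75$. For $f\in H^2$ and any unimodular numbers $\lambda_n$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big|\sum_{n\in E}\lambda_n\xi_n\wh{Bf}(n)\Big|\le\mu^{-1/2}\no{Bf}_N\le C_1\no{f}_2,
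\end{equation}
where $C_1$ is absolute. For $\lambda_n=1$ the sum equals $\int gf\,dm$. Hence $\no{g}_2\le C_1$.

It remains to estimate $F$ and $\RR$. Since $|F|\le e^{3\tau}$, \eqref{eq:chi} shows that the frequencies above $n_0$ contribute at most $e^{3\tau-L}$ to $\no{F}_N$, and at most $C_1e^{3\tau-L}$ to $\no{\RR}_N$. Both bounds tend to $0$.

For the lower frequencies we use \eqref{eq:R}. When $p\le n$ and $j\le l$,
\[
\frac{p+j}{n+l}=e^{-|\log(p+j)-\log(n+l)|}=\int_\R(p+j)^{it}(n+l)^{-it}\frac{dt}{\pi(1+t^2)} .
\]
Apply \eqref{eq:CS} with $\lambda_n=(n+l)^{-it}$ and $\wh f(p)=(p+j)^{it}\,\wh h(p+j)$. The inner double sum in \eqref{eq:R} is then at most $C_1\no{h}_2$ in modulus. Consequently
\[
|\wh\RR(l)|\le3C_1R\tau\sum_{j\le l}|\wh F(j)| .
\]
Harnack's inequality gives $|F(w)|\le e^{6\tau|w|}$. Cauchy's estimates at the radius $\min(1,(l/\tau)^{1/4})$ yield
\[
\sum_{j\le l}|\wh F(j)|\le(l+1)\exp\big(7\tau^{3/4}l^{1/4}\big).
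\]
On the other hand, for $1\le l\le n_0$, \eqref{eq:chi} gives
\[
\chi(lN)\ge\frac{R\tau}9\Big(\frac l{24R^2\tau}\Big)^{1/4}\ge\frac{\sqrt R}{20}\,\tau^{3/4}l^{1/4}\ge8\tau^{3/4}l^{1/4}.
\]
So the frequencies up to $n_0$ contribute $O(\tau^3e^{-\tau^{3/4}})$ to $\no{F}_N$ and to $\no{\RR}_N$. Both seminorms tend to $0$, and the proof is complete.
\end{proof}

\section{Invariant subspaces for essentially unitary shifts}

We would like to multiply $x$ and $y$ by $A(z^N)$ and $B(z^N)$. This is too costly where $|x|$ and $|y|$ are very different, so the block must depend on the local value of $|y/x|$. We first compute the effect of such a variable block. Then we embed the blocks of Section 4 in a suitable family.

\subsection{Separation of scales}

Let $\mathcal H_N$ be the Hilbert space of all $u\in L^2$ with $\wh u(0)=0$ and $\no{u}_2^2+\no{u}_{X,N}^2<\infty$. Fix an annulus $U=\{e^{-d}<|z|<e^d\}$. For a holomorphic map $\Psi_N(z)=\sum_jz^jf_{N,j}$ from $U$ into $L^1$, define
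\[
\Psi_N^\sharp(\zeta)=\sum_{j\in\Z}\zeta^jf_{N,j}(\zeta^N),\qquad\zeta\in\T .
\]
This is the result of substituting $w=z^N$. The operation respects products of $L^2$-valued maps.

\begin{lemma}\label{lem:scales}
Let $N\to\infty$ along a sequence.
\begin{enumerate}[(i)]
\item Suppose that $\Psi_N:U\to\mathcal H_N$ is holomorphic and $\sup_{N,z}\no{\Psi_N(z)}_{X,N}<\infty$. Then $\Psi_N^\sharp\in X\cap L^2$, its constant term tends to $0$, and
\[
\no{\Psi_N^\sharp}_X^2=\int_\T\no{\Psi_N(\zeta)}_{X,N}^2\,dm(\zeta)+o(1).
\]
The same holds with $Y$ in place of $X$.
\item Suppose that $\Psi_N:U\to L^1$ is holomorphic and $\sup_{N,z}\no{\Psi_N(z)}_1<\infty$. Then
\[
\no{\Psi_N^\sharp}_1=\int_\T\no{\Psi_N(\zeta)}_1\,dm(\zeta)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cauchy's estimates give $\no{f_{N,j}}_{X,N}\le Ce^{-d|j|}$. By \eqref{eq:flat}, we have $\omega(k+j)\le C'e^{d|j|/2}\omega(k)$ for all $k,j$. So the terms with $|j|>J$ have total norm $O(e^{-dJ/2})$ in $X$, uniformly in $N$.

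For $N>2J$, the terms with $|j|\le J$ have disjoint spectra, which do not contain $0$. Their squared norms are $(1+o(1))\no{f_{N,j}}_{X,N}^2$, again by \eqref{eq:flat}. The assertions follow from Parseval's identity, on letting $N\to\infty$ and then $J\to\infty$.

(ii) We have $\no{f_{N,j}}_1\le Ce^{-d|j|}$. For almost every $w$, consider the function $\zeta\mapsto|\sum_j\zeta^jf_{N,j}(w)|$. Its average over the $N$ solutions of $\zeta^N=w$ differs from its integral by at most $2\pi N^{-1}\sum_j|j||f_{N,j}(w)|$. Now integrate in $w$.
\end{proof}

\subsection{A family of blocks}

The following construction is modelled on the variational definition of effective coefficients in homogenization theory. Fix $N$, and let $W>0$ be a function on $\T$ with $\log W\in L^\infty$. For $\re s>0$, the Lax--Milgram lemma gives a unique $A_s\in1+\mathcal H_N$, depending holomorphically on $s$, such that
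\begin{equation}\label{eq:LM}
\langle A_s,f\rangle_{X,N}+s\int_\T A_s\bar fW\,dm=0,\qquad f\in\mathcal H_N .
\end{equation}
Put $G(s)=s\int A_sW\,dm$. Taking $f=A_s-1$ shows that
\begin{equation}\label{eq:G}
G(s)=\no{A_s}_{X,N}^2+s\int_\T|A_s|^2W\,dm .
\end{equation}
Thus $G$ maps the right half-plane into itself, and is real on $(0,\infty)$. For $s>0$, $G(s)$ is the minimum of $\no{A}_{X,N}^2+s\int|A|^2W\,dm$ over $A\in1+\mathcal H_N$. Hence $G'(s)=\int|A_s|^2W\,dm$ and $s\inf W\le G(s)\le s\sup W$. In particular, $G$ is an increasing bijection of $(0,\infty)$.

Define
\[
B_s=\frac{sW\overline{A_{\bar s}}}{G(s)},\qquad\gamma(s)=1-\frac{sG'(s)}{G(s)} .
\]
The map $s\mapsto B_s$ is holomorphic, and $\wh B_s(0)=1$. Taking $f=w^n$ in \eqref{eq:LM} gives
\[
\wh B_s(-n)=-\omega(nN)^2\,\overline{\wh A_{\bar s}(n)}/G(s),\qquad n\ne0 .
\]
So $\no{B_s}_{Y,N}=\no{A_{\bar s}}_{X,N}/|G(s)|$. For $s>0$ we obtain $0\le\gamma(s)\le1$ and
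\begin{equation}\label{eq:family}
\no{A_s}_{X,N}^2=\gamma(s)G(s),\qquad\no{B_s}_{Y,N}^2=\frac{\gamma(s)}{G(s)},\qquad\no{A_sB_s}_1=1-\gamma(s).
\end{equation}

Suppose in addition that $G(1)=1$. By the Schwarz--Pick lemma, $|G|$ and $1/|G|$ are bounded on each compact subset of the half-plane, independently of $N$ and $W$. Taking real parts in \eqref{eq:G}, we see that the same is true of
\begin{equation}\label{eq:unif}
\no{A_s}_{X,N},\qquad\no{B_s}_{Y,N},\qquad\no{A_sB_s}_1 .
\end{equation}

\begin{lemma}\label{lem:W}
There are $c_0\in(0,1/2)$ and $\Lambda_0\geq1$ such that, for every $\Lambda\ge\Lambda_0$ and infinitely many $N$, there is $W$ with $G(1)=1$ and
\[
\max\{\gamma(s):\ s>0,\ |\log G(s)|\le2\Lambda\}=c_0 .
\]
\end{lemma}

\begin{proof}
Take $N,A,B$ from Proposition \ref{prop:block}. Let $W$ be $|B|/|A|$, truncated to $[1/Q,Q]$, and equal to $Q$ where $A=0$. Then $|A|^2W\le|AB|+|A|^2/Q$ and $|B|^2/W\le|AB|+|B|^2/Q$. So for large $Q$, both $\int|A|^2W\,dm$ and $\int|B|^2W^{-1}dm$ are at most $\kappa:=1-1/(2C_0)$.

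Using $A$ as a competitor, we get $G(s)\le C_0^2+\kappa s$. On the other hand,
\[
1=\int_\T A_sB\,dm-\sum_{n\ne0}\wh A_s(n)\wh B(-n),
\]
so the Cauchy--Schwarz inequality and \eqref{eq:G} give $1\le G(s)(C_0^2+\kappa/s)$. With $s_0=4C_0^3$, both $G(s_0)$ and $1/G(1/s_0)$ are therefore at most $s_0(1-1/(4C_0))$. Hence
\[
\int_{1/s_0}^{s_0}\gamma(s)\frac{ds}s=2\log s_0-\log\frac{G(s_0)}{G(1/s_0)}\ge\frac1{2C_0}.
\]
Put $\Lambda_0=\log s_0$ and $c_0=1/(4C_0\Lambda_0)$. We have found $s$ with $\gamma(s)\ge c_0$ and $|\log G(s)|\le\Lambda_0$.

Now consider the functions $W^\lambda$, $0\le\lambda\le1$. By the minimum property, the corresponding $G(s)$ is continuous in $(\lambda,s)$. By Vitali's theorem, so is $G'(s)$. Hence the maximum in the statement depends continuously on $\lambda$. It is at least $c_0$ for $\lambda=1$. It is $0$ for $\lambda=0$, since then $G(s)=s$. So it equals $c_0$ for some $\lambda$. Finally, multiplying $W^\lambda$ by a constant only rescales $s$, and we use this to arrange that $G(1)=1$.
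\end{proof}

\subsection{Construction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $|\log\omega(n)|$ does not tend to infinity, then \eqref{eq:flat} shows that Theorem \ref{thm:thick} applies. Otherwise $\omega$ tends to $0$ or to $\infty$ at each end. If the two limits agree, Theorem \ref{thm:up} applies. After a reflection, we may therefore assume \eqref{eq:chiral}. We verify Lemma \ref{lem:key}(ii).

Let $x,y$ be polynomials without zeros on $\T$, and put $\eps=\no{xy}_1$. Choose a real polynomial $\ell$ with $|\ell-\log|y/x||\le1/2$ on $\T$. Let $\Lambda=\max(\Lambda_0,\no{\ell}_\infty)$ and $I=[-2\Lambda,2\Lambda]$.

\textit{Step 1: the family.} Lemma \ref{lem:W} provides, for infinitely many $N$, functions $G_N,\gamma_N$ and blocks $A_{N,s},B_{N,s}$. Where $\log G_N(s)\in I$, the derivative of $\log G_N$ with respect to $\log s$ lies in $[1/2,1]$. So $\log G_N$ has an inverse $s_N$ on $I$, with $s_N(0)=1$, and $\log s_N$ is $2$-Lipschitz.

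Pass to a subsequence along which $G_N\to G$ and $\gamma_N\to\gamma$ locally uniformly, and $s_N\to s_\infty$ uniformly on $I$. Then $\log G(s_\infty(t))=t$ on $I$, and $\gamma(s_\infty(t_*))=c_0$ for some $t_*\in I$. Choose $\beta>0$ such that
\[
\gamma(s_\infty(t))\ge2c_0/3\qquad\text{for }t\in I,\ |t-t_*|\le\beta .
\]

\textit{Step 2: adjusting $|y/x|$.} We make $\log|y/x|$ close to $t_*$ on a substantial set, without changing $xy$. Consider the function equal to $1$ on an arc of measure $1/4$ and to $-1/3$ elsewhere. A suitable Fej\'er mean $\varphi$ of it has mean zero, satisfies $-1/3\le\varphi\le1$, and is at least $1-\beta/(3\Lambda)$ on an arc $\Gamma$ of measure $1/5$. Write $\varphi=\re H$, where $H$ is an analytic polynomial with $H(0)=0$. Put
\[
h(z,w)=\tfrac12\big(t_*-\ell(z)\big)H(w),\qquad x_1=xe^{-h(z,z^M)},\qquad y_1=ye^{h(z,z^M)} .
\]
The functions $e^{\pm h}-1$ contain only positive powers of $w$. By \eqref{eq:chiral} and Lemma \ref{lem:scales}(i), $x_1\to x$ in $X$ and $y_1\to y$ in $Y$ as $M\to\infty$. Fix $M$ so large that these errors are as small as we wish, and that the set $\Omega=\{\zeta\in\T:\zeta^M\in\Gamma\}$ satisfies
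\[
\int_\Omega|xy|\,dm\ge\eps/6 .
\]
We have $x_1y_1=xy$. The function $t(\zeta)=\ell(\zeta)+(t_*-\ell(\zeta))\varphi(\zeta^M)$ takes its values in $I$. It differs from $\log|y_1/x_1|$ by at most $1/2$, and $|t-t_*|\le\beta$ on $\Omega$.

\textit{Step 3: inserting the blocks.} Choose a positive polynomial $s(\zeta)$ uniformly so close to $s_\infty(t(\zeta))$ that, for all large $N$ in our sequence,
\begin{equation}\label{eq:match}
\Big|\log G_N(s(\zeta))-\log\Big|\frac{y_1(\zeta)}{x_1(\zeta)}\Big|\Big|\le1\ \text{ on }\T,\qquad\gamma_N(s(\zeta))\ge\frac{c_0}2\ \text{ on }\Omega .
\end{equation}
On a thin annulus $U$, the functions $x_1,y_1$ are holomorphic and bounded, and $s$ takes its values in a compact subset of the right half-plane. Define
\[
\tilde x=\big(x_1(z)A_{N,s(z)}\big)^\sharp,\qquad\tilde y=\big(y_1(z)B_{N,s(z)}\big)^\sharp .
\]
The quantities \eqref{eq:unif} are uniformly bounded, so Lemma \ref{lem:scales} applies to $\tilde x-x_1$, to $\tilde y-y_1$ and to $\tilde x\tilde y$. By \eqref{eq:family} and \eqref{eq:match},
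\[
\no{\tilde x-x_1}_X^2+\no{\tilde y-y_1}_Y^2=\int_\T\gamma_N(s)\Big(|x_1|^2G_N(s)+\frac{|y_1|^2}{G_N(s)}\Big)dm+o(1)\le2e\,\eps+o(1),
\]
and
\[
\no{\tilde x\tilde y}_1=\int_\T|xy|\big(1-\gamma_N(s)\big)\,dm+o(1)\le\Big(1-\frac{c_0}{12}\Big)\eps+o(1).
\]
The constant terms of $\tilde x-x_1$ and $\tilde y-y_1$ tend to $0$. For large $N$, Lemma \ref{lem:key}(ii) therefore holds with $c=c_0/13$ and $C=7$. These constants do not depend on $x$ and $y$, so a null pair exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shift}]
The operator $T$ is unitarily equivalent to $M_z$ on $\ell^2(\Z,\omega)$, where $\omega(n+1)/\omega(n)=|w_n|$. The two limits $r_+$ and $r_-$ of $|w_n|$ are positive. Put $r=\sqrt{r_+r_-}$. If $r_+=r_-$, the weight $r^{-n}\omega(n)$ satisfies \eqref{eq:flat}, and Theorem \ref{thm:main} applies to it. Otherwise it tends to $\infty$ at both ends or to $0$ at both ends, and Theorem \ref{thm:up} applies. In either case $\ell^2(\Z,\omega)$ has a non-trivial translation invariant subspace, and such a subspace is hyperinvariant.
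\end{proof}

\end{document}
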